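\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{theorem}{section}\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}\newcommand{\cO}{\mathcal O}\newcommand{\cS}{\mathcal S}
\newcommand{\sst}{\mathrm{ss}}
\DeclareMathOperator{\Op}{Op}\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Av}{Av}\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\DR}{DR}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ord}{ord}

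\begin{document}
\title{On opers with complex conjugate monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14D24, 14H60, 11F67, 58J40}
\keywords{Opers, Eichler--Shimura isomorphism, analytic Langlands correspondence,
quantum Hitchin system}

\begin{abstract}
We prove, for every complex simple group of adjoint type, that two opers on a compact
Riemann surface of genus at least two are equal as soon as their monodromies are
complex conjugate. We also prove that the variety of opers meets its complex conjugate
transversally. These are the reality and transversality conjectures of the analytic
Langlands correspondence in the unramified case. They give an Eichler--Shimura
isomorphism at every real oper.
\end{abstract}
\maketitle

\section{Introduction and statement of results}

Let $X$ be a compact Riemann surface of genus $g\geq2$. By the theorem of Eichler and
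Shimura, the periods of holomorphic forms of weight $2k$ on $X$ fill out half of the
cohomology with coefficients in polynomials of degree at most $2k-2$, and this half
meets its complex conjugate only in zero. Opers lead to a nonlinear version of this
statement. Let $G$ be a simply connected complex simple group and $G^\vee$ its
Langlands dual, which is of adjoint type. The $G^\vee$-opers on $X$, in the sense of
Beilinson and Drinfeld \cite{BD}, form an affine space $\Op$ over
$\bigoplus_iH^0(X,K_X^{d_i})$, where the $d_i$ are the degrees of the basic invariant
polynomials. The monodromy $\rho_\chi$ of an oper $\chi$ is irreducible with trivial
centralizer, and $\chi\mapsto\rho_\chi$ is an injective immersion onto a
half-dimensional subvariety of the character variety of $X$. At the oper given by
uniformization, its differential is the classical period map.

The split real form of $G^\vee$ defines a complex conjugation on the character variety,
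and $\chi$ is called \emph{real} if $\rho_\chi\cong\overline{\rho_\chi}$. In the
analytic Langlands correspondence of Teschner \cite{Te} and of Etingof, Frenkel, and
Kazhdan \cite{EFK1,EFK2,EFK3}, real opers describe the spectrum of the quantum Hitchin
system. This theory predicts two properties of the intersection of $\Op$ with its
conjugate $\overline{\Op}$. The first, the reality conjecture, is that the intersection
consists of real opers only. The second is that it is transversal (see
\cite[after Definition 3.7]{EFK3}, and \cite{GW} for the role of both properties in
gauge theory).

Faltings \cite{Fa1} proved transversality for $\mathrm{PGL}_2$. Wakabayashi \cite{Wa}
extended this to a special class of real opers in higher rank, which he calls
permissible. Recently, Dimakis and Wentworth \cite{DW} treated all real
$\mathrm{SL}_n$-opers and proved that they form a discrete set. We know of no earlier
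proof of either prediction that covers the types $D_n$, $E_6$, $E_7$, $E_8$, and $F_4$,
where opers are not given by scalar differential operators. Our main result
establishes both in every type.

\begin{theorem}\label{thm:main}
Let $G^\vee$ be any complex simple group of adjoint type.
\begin{enumerate}
\item If $\chi_1,\chi_2\in\Op$ and $\rho_{\chi_1}\cong\overline{\rho_{\chi_2}}$, then
$\chi_1=\chi_2$.
\item The varieties $\Op$ and $\overline{\Op}$ are transversal at every point of their
intersection.
\end{enumerate}
\end{theorem}

If $\chi$ is real, then the local system $\ad\rho_\chi$ has a canonical real form
$(\ad\rho_\chi)_\R$. A count of dimensions turns part (2) into the following.

\begin{corollary}\label{cor:ES}
For every real oper $\chi$, the real part of the differential of the monodromy map is
an $\R$-linear isomorphism
\[
\bigoplus_iH^0\big(X,K_X^{d_i}\big)\longrightarrow H^1\big(X,(\ad\rho_\chi)_\R\big).
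\]
\end{corollary}

We deduce Theorem \ref{thm:main} from a result on the stack $\Bun_G$ of $G$-bundles
on $X$. In Section \ref{sec:setup} we write a large open part of this stack as
$[U/\Gamma]$, where $U$ is a smooth variety of bundles with level structure. The
nilpotent Higgs fields form a closed conic set $\Lambda\subset T^*U$. Let $U^\circ$ be
the dense open set of stable bundles with no nonzero nilpotent Higgs field, and write
$H^\dagger$ for the formal adjoint of an operator $H$ on half-densities.

\begin{theorem}\label{thm:green}
Let $H$ be a $\Gamma$-invariant differential operator on half-densities on $U$, and let
$\varphi$ be a $\Gamma$-invariant distributional half-density with
$\WF(\varphi)\subset\Lambda$. If $H^\dagger H\varphi=0$, then $H\varphi$ vanishes on
$U^\circ$.
\end{theorem}

\begin{remarks}\leavevmode
\begin{enumerate}
\item The idea that reality should come from the self-adjointness of the quantum
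Hitchin system, and the construction of eigenfunctions by pairing $\cD$-modules, are
taken from \cite{Te,EFK1,GW}. The difficulty is that the eigenfunctions are singular,
so that one cannot integrate by parts. Theorem \ref{thm:green} replaces this
integration by parts, and it needs no growth condition on $\varphi$.
\item The proof rests on the compactness of the semistable nilpotent cone. To get past
the strictly semistable points we add a flag and then integrate it out against a
characteristic form, in the manner of the Becker--Gottlieb transfer.
\item The passage from Theorem \ref{thm:green} to Theorem \ref{thm:main} uses the
results of \cite{BD} and the geometric Langlands theorem \cite{GLC}. The exact
statements are listed in Section \ref{sec:main}.
\item By Corollary \ref{cor:ES} and the implicit function theorem, every real oper
extends uniquely to a family of real opers over a small deformation of $X$.
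\item We do not treat opers with singularities.
\end{enumerate}
\end{remarks}

Section \ref{sec:setup} fixes the notation and constructs a Hermitian form on test
half-densities. Section \ref{sec:green} contains the proof of Theorem \ref{thm:green},
and Section \ref{sec:main} that of Theorem \ref{thm:main}.

\section{Half-densities and averaging}\label{sec:setup}

Choose a quasi-compact open substack of $\Bun_G$ containing every bundle that underlies
a semistable nilpotent Higgs bundle. Fix $x\in X$ and a large integer $n$. The bundles
$P$ in this substack, together with a trivialization on the divisor $nx$, satisfy
$H^0(X,\ad P(-nx))=0$ and form a smooth quasi-projective variety $U$ (see \cite{Va}).
The substack equals $[U/\Gamma]$ with $\Gamma:=G(\cO_{nx})$. The group $\Gamma$ is
connected and has no nontrivial characters, so it has a bi-invariant algebraic volume
form. We write $d\gamma$ for its Haar measure. The square root $K^{1/2}$ of the
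canonical bundle of $\Bun_G$ pulls back to a square root of $K_U$, and half-densities
on $U$ are sections of $K^{1/2}\otimes\overline{K^{1/2}}$. We put
$\langle f,f'\rangle:=\int_Uf\overline{f'}$ and identify the real cotangent bundle of
$U$ with the holomorphic one.

The zero set of the moment map $\mu:T^*U\to(\Lie\Gamma)^*$ consists of the Higgs fields
on the bundles in $U$, and it contains $\Lambda$. Let $U^\sst\subset U$ be the set of
semistable bundles and $\Lambda^\sst\subset\Lambda$ the set of semistable Higgs
bundles. Put $L:=K^{-1/2}$, and let $\cS^m$ be the sheaf on $\Bun_G$ of functions on
$T^*\Bun_G$ that are homogeneous of degree $m$ on the fibres. Since $\mu^{-1}(0)$ is a
complete intersection \cite{BD}, this is the $m$th symmetric power of the tangent
complex. We use the following known results.
\begin{enumerate}
\item[(a)] For a suitable $k>0$, the sections of $L^k$ on $\Bun_G$ embed the moduli
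space of semistable bundles in a projective space. All sections of positive powers of
$L$ vanish at unstable bundles. The group $\Gamma$ acts properly on the set of stable
bundles (see \cite{Fa2}).
\item[(b)] The stack of semistable Higgs bundles has a good moduli space which is
projective over the Hitchin base, and a power of $L$ descends to an ample line bundle
on it \cite{Fa2,Si,HL}. In particular, $[\Lambda^\sst/\Gamma]$ has a projective good
moduli space $\mathcal N$.
\item[(c)] For $j>0$, every section of $L^j$ on the stack of semistable Higgs bundles
extends to $T^*\Bun_G$, and $H^i(\Bun_G,L^j\otimes\cS^m)=0$ for $i>0$ and $m\geq0$.
This is due to Halpern-Leistner and Teleman \cite{HL}.
\end{enumerate}

For half-densities $f,f'\in C_c^\infty(U)$ we set
\begin{equation}\label{eqn:form}
\Av f:=\int_\Gamma\gamma f\,d\gamma,\qquad
(f,f'):=\int_\Gamma\langle\gamma f,f'\rangle\,d\gamma.
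\end{equation}
The action of $\Gamma$ on $U$ is not proper, so convergence has to be proved. It is a
form of the square integrability expected by Braverman and Kazhdan \cite{BK}; compare
\cite{KP} for non-archimedean fields.

\begin{theorem}\label{thm:conv}
For $f,f'\in C_c^\infty(U)$ we have
$\int_\Gamma\langle|\gamma f|,|f'|\rangle\,d\gamma<\infty$.
\end{theorem}

\begin{proof}
\emph{Step 1: reduction to a valuation.}
The variety $Z:=\Gamma\times U$ parametrizes bundles with two level structures. Let
$p_1,p_2:Z\to U$ be the two projections. We may assume that $f$ and $f'$ are supported
in Zariski open sets with nowhere vanishing algebraic top forms $v_1$ and $v_2$, and we
work over the product of these sets. Let $\Omega_j$ be the exterior product of
$p_j^*v_j$ with the volume form of $\Gamma$. We must show that the density
$|\Omega_1||\Omega_2|$ has finite mass over compact subsets of this product.

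Embed $Z$ in a smooth variety $\overline Z$, proper over $U\times U$, as the complement
of a simple normal crossings divisor. For a component $D$ of this divisor put
$a_j:=1+\ord_D\Omega_j$. It suffices to prove that $a_1+a_2>0$.

Let $O$ be the local ring of $D$, and $t$ a uniformizer. Then $a_j$ is the valuation of
$\Omega_j$ on a basis of the module of derivations $\delta$ of $O$ with
$\delta t\in tO$. The maps $p_1,p_2$ give bundles $P,P'$ on $X_O$ with level
structures, whose restrictions to the generic fibre are identified. Let $\eta$ be the
generic point of the special fibre. By the Cartan decomposition, after an \'etale
extension at $\eta$, the identification is given in suitable trivializations by
$t^\lambda$ for a dominant coweight $\lambda$. If $\lambda=0$, it extends over $\eta$
and hence, by normality, over $X_O$. Then $\operatorname{Spec}O$ maps to $Z$, which is
impossible because $\overline Z$ is separated. Thus
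\[
m:=\sum_{\alpha>0}\langle\alpha,\lambda\rangle>0.
\]

\emph{Step 2: a chain of bundles.}
Fix $r\geq2$ and put $O':=O[\tau]$ with $\tau^r=t$. On the regular surface $X_{O'}$,
the bundles $E_0:=\ad P$ and $E_r:=\ad P'$ have a common generic fibre $\cE$. \'Etale
locally at $\eta$ there is a Chevalley basis $(e_b)$ of $E_0$ such that
$(t^{w_b}e_b)$ is a basis of $E_r$, where the $w_b$ are the weights of $\lambda$ on
$\Lie G$. For $0\leq i\leq r$, the lattice with basis $(\tau^{iw_b}e_b)$ equals
$\sum_{w\in\Z}\tau^{iw}(E_0\cap t^{-w}E_r)$, so it is defined at $\eta$ itself.

Let $E_i$ be the sheaf of sections of $\cE$ which lie in this lattice at $\eta$. It is
reflexive, hence locally free. It is closed under the bracket, and its Killing form is
perfect in codimension one, hence everywhere. So $E_i$ is a bundle of semisimple Lie
algebras. In the same way, the lattice $E_i+E_{i+1}$ at $\eta$ defines a vector bundle
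$F_i$. Put
\[
F:=F_0+\dots+F_{r-1}.
\]

A derivation $\delta$ as above extends to $O'$, with $\delta\tau\in\tau O'$. Locally on
$X_{O'}$ it lifts to a derivation $\nabla_i$ of the Lie algebra bundle $E_i$. The
difference of two lifts is a linear derivation of $\cE$, hence a section of $\cE$. At
$\eta$, the lift that kills the $e_b$ preserves every $E_i$. Comparing with this lift
shows that $\nabla_i-\nabla_{i+1}\in F_i$. Therefore
\begin{equation}\label{eqn:nabla}
\nabla_0-\nabla_r\in F.
\end{equation}

\emph{Step 3: a lower bound.}
For a coherent sheaf supported on the special fibre, write $h^i$ for the length over
$O'$ of its $i$th cohomology, and put $e:=h^0-h^1$. We claim that
\begin{equation}\label{eqn:lower}
ra_1\geq-e(F/E_r),\qquad ra_2\geq-e(F/E_0).
\end{equation}
Consider the complex $\cK:=[E_0(-nx)\oplus E_r(-nx)\to F]$ in degrees $0$ and $1$,
given by the difference map. Over the fraction field of $O'$, the group
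$\mathbb H^1(\cK)$ is the tangent space to $Z$. On an affine cover, choose lifts
$\nabla_0^\alpha,\nabla_r^\alpha$ of $\delta$ that preserve the level structures. The
tangent vector $\delta$ is represented by the \v Cech cocycle
\[
\big(\nabla_0^\alpha-\nabla_0^{\alpha'},\ \nabla_r^\alpha-\nabla_r^{\alpha'};\
\nabla_0^\alpha-\nabla_r^\alpha\big).
\]
By \eqref{eqn:nabla}, it lies in the lattice given by the image of $\mathbb H^1(\cK)$.

Since $F=E_0+E_r$ at $\eta$, the cokernel of $\cK$ has support finite over $O'$, and so
$\mathbb H^2(\cK)=0$. This gives exact sequences
\begin{gather*}
0\to H^0\big(F/E_r(-nx)\big)\to\mathbb H^1(\cK)\to H^1\big(E_0(-nx)\big)
\to H^1(F/E_r)\to0,\\
0\to H^0(E_r|_{nx})\to H^0\big(F/E_r(-nx)\big)\to H^0(F/E_r)\to0.
\end{gather*}
Here $H^1(E_0(-nx))$ is the pullback of $TU$ by $p_1$, and
$H^0(E_r|_{nx})=\Lie\Gamma\otimes O'$. The form $\Omega_1$ is a unit on the product of
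the determinants of these two free modules. Its valuation on the image of
$\mathbb H^1(\cK)$ is thus at least $h^1(F/E_r)-h^0(F/E_r)$. This proves the first
inequality of \eqref{eqn:lower}, and the second follows by symmetry.

\emph{Step 4: Riemann--Roch.}
Filter $F/E_0$ by the partial sums $F_0+\dots+F_i$. The sheaf $F_i/E_i$ surjects onto
the $i$th graded piece, and the surjection is bijective at $\eta$. It is an
isomorphism, because a quotient of two vector bundles on a regular surface has no
nonzero subsheaf with finite support. Treating $F/E_r$ in the same way, we find
\begin{multline}\label{eqn:sum}
e(F/E_0)+e(F/E_r)=e(F_0/E_0)+e(F_{r-1}/E_r)\\
+\sum_{0<i<r}\big(e(F_i/E_i)+e(F_{i-1}/E_i)\big).
\end{multline}

Now filter $F_i/E_i$ by the kernels of $\tau^j$. For $j\geq1$, multiplication by
$\tau^j$ identifies the $j$th graded piece with a subsheaf $A_j$ of $E_i/\tau E_i$,
spanned generically by the basis vectors with $w_b\leq-j$. Likewise $F_{i-1}/E_i$ has
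graded pieces $B_j\subset E_i/\tau E_i$, spanned generically by those with $w_b\geq j$.
The Killing form pairs $A_j$ and $B_j$ perfectly at $\eta$, so
$\deg A_j+\deg B_j\leq0$. The ranks of the $A_j$ add up to $m$, as do those of the
$B_j$. Hence each term of the sum over $i$ in \eqref{eqn:sum} is at most $2(1-g)m$.

The two remaining terms involve at most $\max_bw_b$ subsheaves of each of the special
fibres of $\ad P$ and $\ad P'$. Their sum is therefore at most a constant $C$
independent of $r$. With \eqref{eqn:lower} we obtain
\[
r(a_1+a_2)\geq2(g-1)m(r-1)-C.
\]
Letting $r\to\infty$ gives $a_1+a_2\geq2(g-1)m>0$.
\end{proof}

Thus $\Av f$ is locally integrable on $U$, and $(f,f')=\langle f,\Av f'\rangle$. Since
$\Gamma$ acts properly on $U^\circ$, there is a smooth function $\varrho\geq0$ on
$U^\circ$ with $\Av\varrho=1$, whose support is proper over $U^\circ/\Gamma$. Fubini's
theorem gives
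\[
(f,f')=\int_{U^\circ}\varrho\,\Av f\,\overline{\Av f'}.
\]
So \eqref{eqn:form} is a positive semidefinite Hermitian form. The seminorm
$\|f\|:=(f,f)^{1/2}$ has the following properties.
\begin{enumerate}
\item[(i)] For $f$ supported in a fixed compact set, $\|f\|\leq C\sup|f|$.
\item[(ii)] For $\gamma\in\Gamma$ we have $\|\gamma f-f\|=0$.
\item[(iii)] If $H$ is a $\Gamma$-invariant differential operator, then
$(Hf,f')=(f,H^\dagger f')$.
\end{enumerate}

\section{Proof of Theorem \ref{thm:green}}\label{sec:green}

Let $\mathcal V$ be the space of $\Gamma$-invariant distributional half-densities on
$U$ with wave front set in $\Lambda$. Its elements are smooth on $U^\circ$, and it is
preserved by invariant differential operators. We represent each element by a family of
test half-densities depending on a parameter $\hbar\to0^+$.

\begin{proposition}\label{prop:rep}
There are linear maps $I_\hbar:\mathcal V\to C_c^\infty(U)$ such that the following
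statements hold for every $\psi\in\mathcal V$.
\begin{enumerate}
\item We have $\|I_\hbar\psi\|=O(\hbar^{-M})$ for some $M$.
\item For every $\Gamma$-invariant differential operator $H$, we have
$\|HI_\hbar\psi-I_\hbar H\psi\|=O(\hbar^\infty)$.
\item If $\psi$ does not vanish identically on $U^\circ$, then
$\liminf_{\hbar\to0}\|I_\hbar\psi\|>0$.
\end{enumerate}
\end{proposition}

The proof requires four lemmas. The first provides the test half-densities for part (3).

\begin{lemma}\label{lem:test}
If $\psi\in\mathcal V$ does not vanish identically on $U^\circ$, then there is
$h\in C_c^\infty(U^\circ)$ with $\langle\psi,h\rangle\neq0$ and
$\WF(\Av h)\cap\Lambda^\sst=\emptyset$.
\end{lemma}

\begin{proof}
Choose $u_0\in U^\circ$ with $\psi(u_0)\neq0$. With $k$ as in (a), choose a basis
$\theta_0,\dots,\theta_q$ of $H^0(\Bun_G,L^k)$ with $\theta_0(u_0)\neq0$. Put
\[
\Theta:=\Phi(\theta_1/\theta_0,\dots,\theta_q/\theta_0)\,|\theta_0|^{-2/k},
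\]
extended by zero, where $\Phi\geq0$ is a bump function with small support around the
image of $u_0$. This invariant half-density is smooth on $U^\sst$, and it equals
$\Av h$ for $h:=\varrho\Theta\in C_c^\infty(U^\circ)$. The invariant function
$\psi|\theta_0|^{2/k}$ is close to a nonzero constant on $\supp h$, so
$\langle\psi,h\rangle\neq0$.

It remains to consider a point $z\in\Lambda^\sst$ over an unstable bundle. By (b) and
(c), there are $l>0$, $m\geq0$, and $p\in H^0(\Bun_G,L^{kl}\otimes\cS^m)$ with
$p(z)\neq0$. By (a), we have $m>0$. Consider the sheaf on $\Bun_G$ of differential
operators
\[
K^{1/2}\otimes L^{ks}\longrightarrow K^{1/2}\otimes L^{k(s+l)}
\]
that depend polynomially on $s$. Equivalently, these are the homogeneous operators on
the $\C^\times$-bundle of $L^k$. Filter this sheaf by order, giving $s$ order one. The
graded pieces are finite sums of sheaves $L^{kl}\otimes\cS^j$. By the vanishing in (c),
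there is a global section $Q(s)$ of order $m$ such that $Q(0)$ has principal symbol $p$.

Locally on $U$, trivialize $L$ and represent $Q(s)$ by a holomorphic differential
operator of order $m$, polynomial in $s$. Where $\theta_0\neq0$ we have
\begin{equation}\label{eqn:Q}
Q(s)\big(|\theta_0|^{2s}\Theta\big)=\theta_0^l\,|\theta_0|^{2s}\,\Theta_s,\qquad
\Theta_s:=\theta_0^{-l-s}Q(s)\theta_0^s\,\Theta.
\end{equation}
The half-density $\Theta_s$ is globally defined on $\{\theta_0\neq0\}$. It is smooth,
invariant, polynomial in $s$, and supported in $\supp\Theta$. Hence
$\Theta_s=\Av(\varrho\Theta_s)$ is locally integrable on $U$.

If $\operatorname{Re}s$ is large, the formula for $\Theta$ shows that
$|\theta_0|^{2s}\Theta$ is of class $C^m$ across $\{\theta_0=0\}$. For such $s$,
\eqref{eqn:Q} is therefore an identity of distributions across this set. Both sides are
holomorphic for $\operatorname{Re}s>0$ and continuous as $s\to0^+$. It follows that
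$Q(0)\Theta$ is locally integrable.

Invariance gives $\WF(\Theta)\subset\mu^{-1}(0)$. By elliptic regularity, $\Theta$ is
thus microlocally in the Sobolev space $H^{m-M_0}$ outside the closed set
$\mu^{-1}(0)\cap\{p=0\}$, where $M_0$ depends only on $\dim U$. Replacing $p$ by its
powers leaves this set unchanged and makes $m$ arbitrarily large. Hence
$z\notin\WF(\Theta)$.
\end{proof}

The action of $\Gamma$ on $\Lambda^\sst$ is still not proper. We repair this with the
flag variety $Y:=G/B$, on which $\Gamma$ acts through $G$.

\begin{lemma}\label{lem:flag}
There is an invariant open set $W\subset\Lambda^\sst\times Y$ on which $\Gamma$ acts
properly with compact quotient, and which contains $\{(u,0)\}\times Y$ for every
$u\in U^\circ$.
\end{lemma}

\begin{proof}
Let $T\subset B$ be a maximal torus. Only finitely many subtori of $T$ occur as
identity components of stabilizers in $T$ of points of $\Lambda$. Choose a character
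$\nu$ of $T$ which is nontrivial on each nontrivial one of them, and whose line bundle
$L_\nu$ on $Y$ is ample.

Let $W$ be the semistable locus of $L_\nu$ relative to $\mathcal N$. That is, a point
lies in $W$ if some invariant section of a positive power of $L_\nu$, defined over an
affine open subset of $\mathcal N$, does not vanish there. By relative geometric
invariant theory (see \cite{Al}), the stack $[W/\Gamma]$ has a good moduli space which
is projective over $\mathcal N$, and hence projective.

A point of $W$ with closed orbit has reductive stabilizer. Suppose that this stabilizer
contains a nontrivial torus. The preimage of $B$ in $\Gamma$ is connected and solvable
with maximal torus $T$. So after translation the point is $(z,B)$ and the torus lies in
$T$. The identity component of the stabilizer of $z$ in $T$ is then nontrivial, and by
semistability $\nu$ is trivial on it. This contradicts the choice of $\nu$. Thus closed
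orbits have finite stabilizers, and by semicontinuity all orbits do.

After inducing from $\Gamma$ to a general linear group containing it, the map to the
moduli space is an affine geometric quotient by a reductive group with finite
stabilizers. The action is therefore proper \cite[Proposition 0.8]{MFK}, and the
quotient is compact.

Finally, let $u\in U^\circ$. The orbit of the stable Higgs bundle $(u,0)$ is closed in
$\Lambda^\sst$ and has finite stabilizer. Some power of $L_\nu$ has a section which is
invariant under this finite group and nonzero at a given point of $Y$. It defines an
invariant section over the product of the orbit with $Y$. This section extends over an
affine open subset of $\mathcal N$, because direct image to a good moduli space is
exact.
\end{proof}

We next recall the semiclassical calculus; see \cite[Appendix E]{DZ}. Let $\cA$ be the
sheaf of algebras on $T^*U$ of formal semiclassical pseudodifferential operators on
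half-densities. In coordinates, its sections are Laurent series in $\hbar$ with smooth
coefficients. It is $\Gamma$-equivariant and admits partitions of unity, and every
differential operator is a global section.

A compactly supported section $b$ has a quantization $\widehat b$, unique modulo
$O(\hbar^\infty)$. For a fixed distribution $\psi$, the half-density $\widehat b\psi$
is smooth, has support in a fixed compact set, and grows at most polynomially in
$\hbar^{-1}$ in every $C^j$-norm. It is $O(\hbar^\infty)$ in all these norms if
$\supp b$ is disjoint from
\[
\WF_\hbar(\psi):=\WF(\psi)\cup\{(u,0):u\in\supp\psi\}.
\]
Modulo $O(\hbar^\infty)$, quantization respects adjoints, products with differential
operators, and the action of $\gamma\in\Gamma$, locally uniformly in $\gamma$. Note
that $\WF_\hbar(\psi)\subset\Lambda$ for $\psi\in\mathcal V$.

Put $N_Y:=\dim_\C Y$. Let $\cA^j$ be the space of germs along $W$, inside
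$T^*U\times Y$, of $j$-forms in the $Y$-direction with values in $\cA$. With the
exterior derivative $d$ of $Y$, this is a differential graded algebra on which $\Gamma$
acts. Let $\cA_c^j$ consist of the germs whose support in $W$ is compact. By
properness, for $a\in\cA_c^j$ the integral $\Av a=\int_\Gamma\gamma a\,d\gamma$
involves only a compact set of $\gamma$ near each point of $W$. It defines an invariant
element of $\cA^j$.

Choose $\beta_0\in\cA_c^0$ whose principal symbol is nonnegative, and positive on a
compact set meeting every orbit in $W$. Then $\Av\beta_0$ is elliptic, hence
invertible, and
\[
\beta:=\beta_0(\Av\beta_0)^{-1}\in\cA_c^0\qquad\text{satisfies}\qquad\Av\beta=1.
\]

The set $W$ is open in the closed set $\Lambda\times Y$. So every $a\in\cA_c^{2N_Y}$
has a compactly supported representative on $T^*U\times Y$ which vanishes near
$(\Lambda\times Y)\setminus W$. Let $J(a)$ be the quantization of its integral over
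$Y$. For $\psi\in\mathcal V$, the half-density $J(a)\psi$ is independent of the choices
modulo $O(\hbar^\infty)$.

\begin{lemma}\label{lem:stokes}
Let $a\in\cA_c^{2N_Y}$, and suppose that $\Av a=d\alpha$ for an invariant
$\alpha\in\cA^{2N_Y-1}$. Then $\|J(a)\psi\|=O(\hbar^\infty)$ for all
$\psi\in\mathcal V$.
\end{lemma}

\begin{proof}
The germ $d(\beta\alpha)$ has average $d\alpha$, and its integral over $Y$ is zero.
Subtracting it, we may assume that $\Av a=0$. Let $S\subset\Gamma$ be a compact
neighbourhood of $\{\gamma:\gamma\supp\beta\cap\supp a\neq\emptyset\}$, and put
$a_\gamma:=\beta\cdot\gamma^{-1}a$. Then
\[
\int_S(\gamma a_\gamma-a_\gamma)\,d\gamma=(\Av\beta)\,a-\beta\,\Av a=a.
\]
If we form $a_\gamma$ from fixed representatives of $\beta$ and $a$, this identity
holds near $\Lambda\times Y$. Since $\psi$ is invariant, it follows that
\[
J(a)\psi=\int_S\big(\gamma(J(a_\gamma)\psi)-J(a_\gamma)\psi\big)\,d\gamma
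+O(\hbar^\infty).
\]
Properties (i) and (ii) of the seminorm give the claim.
\end{proof}

The variety $Y$ has no invariant volume form. The next lemma supplies a substitute with
values in $\cA$.

\begin{lemma}\label{lem:omega}
There is an invariant $\omega\in\cA^{2N_Y}$ with the following properties.
\begin{enumerate}
\item For every $u\in U^\circ$, we have $\int_Y\omega=1$ near $(u,0)$.
\item For every invariant differential operator $H$ on $U$, there is an invariant
$\alpha\in\cA^{2N_Y-1}$ with $[H,\omega]=d\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a smooth connection $\nabla$ on $L_\nu$. Let $c_0$ be its curvature, multiplied
by a constant so that $\int_Yc_0^{N_Y}=1$. Let $\sigma_\gamma$ be the one-form
$\gamma\nabla-\nabla$, multiplied by the same constant. Then
\[
\gamma c_0=c_0+d\sigma_\gamma,\qquad
\sigma_{\gamma\gamma'}=\sigma_\gamma+\gamma\sigma_{\gamma'}.
\]
Put $\vartheta:=\int_\Gamma(\gamma\beta)\,\sigma_\gamma\,d\gamma\in\cA^1$. The cocycle
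relation and $\Av\beta=1$ give $\gamma\vartheta=\vartheta-\sigma_\gamma$. Hence
$c:=c_0+d\vartheta$ is closed and invariant. We take $\omega:=c^{N_Y}$.

The difference $\omega-c_0^{N_Y}$ is exact. Since $\{(u,0)\}\times Y\subset W$ for
$u\in U^\circ$, Stokes' theorem proves (1).

The scalar forms $c_0$ and $\sigma_\gamma$ on $Y$ commute with $H$. So $[H,\vartheta]$
is invariant and $[H,c]=d[H,\vartheta]$. Therefore (2) holds with
\[
\alpha:=\sum_{j=0}^{N_Y-1}c^j\,[H,\vartheta]\,c^{N_Y-1-j}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rep}]
Fix a representative $b$ of $\int_Y\beta\omega$ as above, and put
$I_\hbar:=\widehat b=J(\beta\omega)$. Part (1) follows from (i). For (2), note that
\[
HI_\hbar\psi-I_\hbar H\psi=J(H\beta\omega-\beta\omega H)\psi+O(\hbar^\infty).
\]
The germ on the right has average $[H,\omega]$, so Lemmas \ref{lem:stokes} and
\ref{lem:omega} apply.

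For (3), take $h$ as in Lemma \ref{lem:test}. By the Cauchy--Schwarz inequality, it is
enough to show that
\begin{equation}\label{eqn:repro}
(I_\hbar\psi,h)=\langle\psi,h\rangle+O(\hbar^\infty).
\end{equation}
The left side equals $\langle\widehat b\psi,\Av h\rangle$. A point $(u,0)$ lies in
$\Lambda^\sst$ only if $u\in U^\sst$, and $\Gamma\supp h$ is closed in $U^\sst$.
Together with Lemma \ref{lem:test}, this gives
\[
\WF_\hbar(\Av h)\cap\Lambda^\sst\subset\Sigma:=\{(u,0):u\in\Gamma\supp h\},
\]
and $\Sigma$ is closed in $\Lambda^\sst$. The set $\supp b\cap\Lambda$ is a compact
subset of $\Lambda^\sst$. We may thus choose a function
$\kappa\in C_c^\infty(U^\circ)$ equal to $1$ near the projection of
$\Sigma\cap\supp b$.

The support of $(1-\kappa)b$ is disjoint from $\WF_\hbar(\psi)\cap\WF_\hbar(\Av h)$.
By a partition of unity, this part of $b$ contributes $O(\hbar^\infty)$. Since $\Gamma$
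acts properly on $U^\circ$, the set of $\gamma$ for which $\gamma\supp\kappa$ meets
$\supp h$ has a compact neighbourhood $S$. Using the invariance of $\psi$, we obtain
modulo $O(\hbar^\infty)$
\[
(I_\hbar\psi,h)\equiv\int_S\langle\gamma(\kappa\widehat b\psi),h\rangle\,d\gamma
\equiv\langle\widehat{b'}\psi,h\rangle,\qquad b':=\int_S\gamma(\kappa b)\,d\gamma.
\]
The germs of $\kappa b$ and $b$ agree at every point of $\Sigma$. Hence, near $(u,0)$
with $u\in\supp h$, we have
\[
b'=\int_Y\Av(\beta\omega)=\int_Y\omega=1.
\]
As $h$ is smooth, these points make up $\WF_\hbar(h)$. So the adjoint of
$\widehat{b'}$ fixes $h$ modulo $O(\hbar^\infty)$, and \eqref{eqn:repro} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:green}]
Put $\psi:=H\varphi\in\mathcal V$, so that $H^\dagger\psi=0$. We apply Proposition
\ref{prop:rep} (1) and (2) to the invariant operators $H$ and $H^\dagger$, and use
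(iii). Modulo $O(\hbar^\infty)$ this gives
\[
\|I_\hbar\psi\|^2\equiv(HI_\hbar\varphi,I_\hbar\psi)
=(I_\hbar\varphi,H^\dagger I_\hbar\psi)
\equiv(I_\hbar\varphi,I_\hbar H^\dagger\psi)=0.
\]
By Proposition \ref{prop:rep} (3), $\psi$ vanishes on $U^\circ$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Let $\cD$ be the sheaf of algebraic differential operators on $K^{1/2}$ over $U$. It
has a transposition $H\mapsto H^t$, and on half-densities we have
$H^\dagger=\overline{H^t}$. Let $R$ be either $\C$ or
$\C[\varepsilon]/(\varepsilon^2)$, with the conjugation that fixes $\varepsilon$. Put
$N:=(g-1)\dim G$. We need four more known results. In (e) and (f), $\cD$-modules are
untwisted by means of the line bundle $K^{1/2}$.

\begin{enumerate}
\item[(d)] There are coordinates $y_1,\dots,y_N$ on $\Op$ and corresponding commuting
$\Gamma$-invariant sections $H_1,\dots,H_N$ of $\cD$, whose principal symbols restrict
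on $\mu^{-1}(0)$ to the components of the Hitchin map. These symbols and the components
of $\mu$ form a regular sequence with zero set $\Lambda$. The $H_i$ come from the
centre of the completed enveloping algebra at the critical level, acting at $x$
\cite[\S\S2--3]{BD}.
\item[(e)] For $\chi\in\Op(R)$, let $M_\chi$ be the quotient of $\cD\otimes R$ by the
left ideal generated by $\Lie\Gamma$ and the $H_i-y_i(\chi)$. It is the pullback to $U$
of an $R$-flat Hecke eigensheaf on $\Bun_G$ with eigenvalue $\rho_\chi$
\cite[\S5]{BD}. It has nilpotent singular support, and it is regular holonomic
\cite[Corollary 16.5.6]{AGKRRV}.
\item[(f)] Let $\rho$ be a $G^\vee$-local system over $R$ whose reduction to $\C$ is
irreducible. The category of Betti Hecke eigensheaves with eigenvalue $\rho$ is
$R$-linearly equivalent to the derived category of $R$-modules, compatibly with
reduction to $\C$. This is the base change to $\rho$ of the Betti geometric Langlands
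equivalence \cite{GLC}; compare Section 6 of part I.
\item[(g)] Let $M$ and $M'$ be regular holonomic $\cD$-modules. Then the
$\cD\otimes\overline\cD$-linear maps from $M\otimes\overline{M'}$ to distributional
half-densities correspond, functorially in $M$ and $M'$, to the morphisms from
$\overline{\DR(M')}$ to the Verdier dual of $\DR(M)$. This is Kashiwara's conjugation
theorem \cite{Ka}.
\end{enumerate}

Define $M_\chi^t$ in the same way as $M_\chi$, with $H_i^t$ in place of $H_i$. By (d),
the Chevalley--Eilenberg complex of the Lie algebra $\Lie\Gamma\oplus\C^N$ is a free
resolution of $M_\chi$. This Lie algebra is unimodular, transposition acts by $-1$ on
$\Lie\Gamma$, and the $R$-module $R$ is isomorphic to its $\C$-linear dual. Dualizing
the resolution therefore identifies $M_\chi^t$, $R$-linearly, with the holonomic dual of
$M_\chi$. It also follows from (d) that the associated graded module of $M_\chi$ is
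independent of $\chi$. So on $U^\circ$ the module $M_\chi$ is a vector bundle whose
rank is positive and independent of $\chi$.

\begin{lemma}\label{lem:pairing}
Let $\chi_1,\chi_2\in\Op(R)$ satisfy $\rho_{\chi_1}\cong\overline{\rho_{\chi_2}}$. Then
there is a $\cD\otimes\overline\cD$-linear pairing $C$ on
$M_{\chi_1}\otimes\overline{M_{\chi_2}^t}$, with values in distributional
half-densities, which is nondegenerate on $U^\circ$. If $R\neq\C$, it satisfies
$C(\varepsilon m,\overline{m'})=C(m,\overline{\varepsilon m'})$.
\end{lemma}

\begin{proof}
The geometric Satake equivalence is defined over $\R$, where it yields the split form
of $G^\vee$. Hence conjugation of coefficients turns a Betti eigensheaf with eigenvalue
$\rho$ into one with eigenvalue $\overline\rho$. By (e), both $\DR(M_{\chi_1})$ and
$\overline{\DR(M_{\chi_2})}$ therefore come from $R$-flat perverse eigensheaves with
eigenvalue $\rho_{\chi_1}$. Let $V_1$ and $V_2$ be the complexes of $R$-modules attached
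to them by (f).

The reduction to $\C$ of the $j$th eigensheaf is the tensor product of
$V_j\otimes_R^{\mathbb L}\C$ with one fixed complex of sheaves. Both reductions are
nonzero, constructible, and perverse. So the complexes $V_j\otimes_R^{\mathbb L}\C$
are finite-dimensional and concentrated in one common degree. Their dimensions agree,
because the ranks on $U^\circ$ agree. Thus $V_1$ and $V_2$ are free $R$-modules of the
same rank, placed in the same degree. This gives an $R$-linear isomorphism
\[
\DR(M_{\chi_1})\cong\overline{\DR(M_{\chi_2})}.
\]
We pass to Verdier duals and apply (g). On $U^\circ$, the resulting pairing comes from
a perfect pairing of local systems.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For (1), apply Lemma \ref{lem:pairing} with $R=\C$ and put
$\varphi:=C(1,\overline1)$. This half-density is killed by $\Lie\Gamma$ and by its
conjugate, so it is $\Gamma$-invariant. Moreover,
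\[
H_i\varphi=y_i(\chi_1)\varphi,\qquad
H_i^\dagger\varphi=\overline{y_i(\chi_2)}\,\varphi.
\]
By (d) and elliptic regularity, $\WF(\varphi)\subset\Lambda$. Since $1$ generates both
modules and $C$ is nondegenerate on $U^\circ$, the restriction of $\varphi$ to
$U^\circ$ is nonzero. For $H:=H_i-y_i(\chi_2)$ we have
\[
H\varphi=\big(y_i(\chi_1)-y_i(\chi_2)\big)\varphi,\qquad H^\dagger H\varphi=0.
\]
Theorem \ref{thm:green} gives $y_i(\chi_1)=y_i(\chi_2)$ for all $i$, and hence
$\chi_1=\chi_2$.

We turn to (2). By (1), a point of the intersection is the monodromy of a real oper
$\chi$. The two varieties are half-dimensional, so we must show that a common tangent
vector is zero. Such a vector gives $v_1,v_2\in T_\chi\Op$ for which
$\chi_j:=\chi+\varepsilon v_j$ satisfy $\rho_{\chi_1}\cong\overline{\rho_{\chi_2}}$
over $R=\C[\varepsilon]/(\varepsilon^2)$. With $C$ as in Lemma \ref{lem:pairing}, put
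\[
\varphi:=C(1,\overline1),\qquad\psi:=C(\varepsilon,\overline1).
\]
Both are invariant. By flatness, $\varepsilon$ is a nonzero section of $M_{\chi_1}$ on
$U^\circ$, so $\psi$ does not vanish identically there. For $H:=H_i-y_i(\chi)$ we find
\[
H\varphi=dy_i(v_1)\,\psi,\qquad H\psi=0,\qquad
H^\dagger\psi=\overline{dy_i(v_2)}\,C(\varepsilon,\overline\varepsilon)=0.
\]
The first two equations, taken for all $i$, show that $\WF(\varphi)\subset\Lambda$. The
first and the third show that $H^\dagger H\varphi=0$. Theorem \ref{thm:green} now gives
$dy_i(v_1)=0$ for all $i$. Thus $v_1=0$, as required.
\end{proof}

\end{document}
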